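\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\imag}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Corners of vortex patches]{Evolution of the corners of a vortex patch by means of the Beurling transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega_0\subset\C$ be a Jordan domain with piecewise $\CC^{1,\alpha}$ boundary and no right angles, and let $\Omega_t$ be its evolution as a vortex patch of the Euler equation. We prove that, at every time $t$ in some interval $(0,T]$, each interior angle $\Theta$ has been replaced by the multiple of $\pi$ nearest to $\Theta$. So acute corners have become cusps and obtuse corners have disappeared. Moreover, the velocity has become Lipschitz. At distance $r$ from a vertex, the opening of $\Omega_t$ differs from its limit by a quantity comparable to
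$$(1+t\,|\log r|)^{-2\Lambda},$$
where $\Lambda=\Lambda(\Theta)>1$ is given by an ordinary differential equation. This proves a conjecture of Cohen and Danchin at fixed positive times, with the sharp rate. The previous result, by Elgindi and Jo, concerned acute corners at times $t(r)$ tending to $0$ with $r$.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines what the planar Euler equation does to a corner of a vortex patch. Unless the two sides of the corner are perpendicular, they become tangent instantly, at a logarithmic rate which we compute.

The velocity induced by a bounded set $\Omega\subset\C$ is the field $u$ given by
\begin{equation}\label{eqbs}
\ol{u(z)}=\frac1{2\pi i}\int_\Omega\frac{dm(\zeta)}{z-\zeta},
\end{equation}
where $m$ is Lebesgue measure. A vortex patch is a family of sets $\Omega_t=\Phi_t(\Omega_0)$, where $\Phi_t$ is the flow of the velocity $u(t,\cdot)$ induced by $\Omega_t$. By Yudovich's theorem \cite{Y}, every bounded $\Omega_0$ generates a unique vortex patch.

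We call a Jordan domain $\Omega_0$ a curvilinear polygon if its boundary consists of finitely many closed arcs of class $\CC^{1,\alpha}$, $0<\alpha<1$ (the sides), which meet at one or more vertices with interior angles in $(0,2\pi)\setminus\{\pi\}$. It has no right angles if none of these angles is $\pi/2$ or $3\pi/2$. For such an angle $\Theta$ we set
$$\Theta^*=\begin{cases}0&\text{if }0<\Theta<\pi/2,\\ \pi&\text{if }\pi/2<\Theta<3\pi/2,\\ 2\pi&\text{if }3\pi/2<\Theta<2\pi.\end{cases}$$

Boundaries of class $\CC^{1,\alpha}$ keep their regularity for all time, by the work of Chemin \cite{Ch} and of Bertozzi and Constantin \cite{BC}. Danchin proved that a singular boundary stays regular away from the transported singular set \cite{D1}, and that regular cusps persist \cite{D2}. Corners behave differently. The computations of Carrillo and Soler \cite{CS} and of Cohen and Danchin \cite{CD} indicate that acute corners close and obtuse corners open. Cohen and Danchin conjectured that an acute corner turns at once into a cusp whose sharpness is only logarithmic \cite[p.~496]{CD}. Elgindi and Jeong \cite{EJe} showed that corners persist when they are arranged with $m$-fold symmetry, $m\geq3$, around a common vertex, and they derived a formal self-similar model for the case without such symmetry. The closest result to ours is due to Elgindi and Jo.

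\begin{theorem*}[\cite{EJo}]
Suppose that $\Omega_0$ is asymptotic in measure to an acute sector at $z_0$. Then there are times $t(r)$, with $t(r)\to0$ as $r\to0$, such that
$$\lim_{r\to0}\,r^{-2}\,m\bigl(\Omega_{t(r)}\cap B(\Phi_{t(r)}(z_0),r)\bigr)=0.$$
\end{theorem*}

Here $t(r)$ is only slightly larger than $1/|\log r|$, and the authors ask for a result without this restriction. Since time and scale tend to zero together, the theorem does not describe the vertex of $\Omega_t$ for any fixed $t>0$. Our main result does this.

\begin{theorem}\label{teo1}
Let $\Omega_0$ be a curvilinear polygon with no right angles. There is $T>0$ such that the following holds for every $0<t\leq T$.
\begin{itemize}
\item[(a)] The image under $\Phi_t$ of each side of $\Omega_0$ is an arc of class $\CC^1$ up to its end points, with Dini continuous tangent.
\item[(b)] If $z_0$ is a vertex of $\Omega_0$ with angle $\Theta$, then the interior angle of $\Omega_t$ at $\Phi_t(z_0)$ equals $\Theta^*$.
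\item[(c)] The velocity $u(t,\cdot)$ is Lipschitz in $\C$, and $\|\nabla u(t,\cdot)\|_\infty\approx 1/t$.
\end{itemize}
\end{theorem}

The gradient of the initial velocity has a logarithmic singularity at each vertex, so (c) is a regularizing effect. For obtuse corners the boundary is regularized too.

\begin{coro}
If all the angles of a curvilinear polygon $\Omega_0$ lie in $(\pi/2,3\pi/2)$, then $\Omega_t$ is a $\CC^1$ domain for all small $t>0$.
\end{coro}

For example, a regular pentagon becomes a $\CC^1$ domain, while an equilateral triangle acquires three cusps. We make no claim about right angles, which can survive: Huang, Tong and Zheng \cite{HTZ} have constructed uniformly rotating patches with such corners. Notice also that our hypothesis on the sides is stronger than the measure theoretic one in \cite{EJo}.

Part (b) will follow from a sharp estimate which is uniform in time and scale. Given $\Theta$, let $Q$ solve
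\begin{equation}\label{eqQ}
Q''+\frac{Q'}s=\frac{\sinh Q}{\cosh^3Q}\quad(s>0),\qquad \tanh Q(0)=|\cos\Theta|,\quad Q'(0)=0,
\end{equation}
and put
\begin{equation}\label{eqLam}
\Lambda=\Lambda(\Theta)=\frac12\lim_{s\to\infty}sQ'(s).
\end{equation}
We will see that $1<\Lambda<1/|\cos\Theta|$.

\begin{theorem}\label{teo2}
Let $\Omega_0$ be as in Theorem \ref{teo1}, and let $z_0$ be a vertex with angle $\Theta$. Denote by $\Theta(t,r)$ the angular measure of $\Omega_t\cap\partial B(\Phi_t(z_0),r)$. There are $T,r_0>0$ such that, for $0\leq t\leq T$ and $0<r\leq r_0$, this set is a single arc and
\begin{equation}\label{eqrate}
\frac{\Theta(t,r)-\Theta^*}{\Theta-\Theta^*}\approx\Bigl(1+t\log\frac1r\Bigr)^{-2\Lambda(\Theta)},
\end{equation}
with constants depending only on $\Omega_0$.
\end{theorem}

Thus, at a fixed time, the cusp born from an acute corner has width comparable to $r|\log r|^{-2\Lambda}$ at distance $r$ from its tip. This is the behavior conjectured in \cite{CD}. The lower bound in \eqref{eqrate} also shows that a flattened corner is not of class $\CC^{1,\beta}$ for any $\beta>0$.

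The proof rests on an idea from Tolsa's work \cite{T} on the Beurling transform $B$, and from its companion \cite{CT}. A half plane contributes nothing to the derivative of $B\chi_\Omega$. Hence the oscillation of $B\chi_\Omega$ at a given scale is governed by the deviation of $\partial\Omega$ from a line at the nearby scales, and errors of the same form can be absorbed if they carry a small factor. The underlying cancellation also appears in \cite{BC} and \cite{MOV}.

For a patch, the strain of the fluid is $\frac1{2i}B\chi_{\Omega_t}$. We measure flatness by the oscillation of the square of the unit tangent. This ignores orientation, so that a cusp counts as flat. Suppose that near some scale the tangent vectors have been stretched by a factor $w$. If their cross products have stayed bounded, then the boundary is flat up to an error $w^{-2}$, and so the strain oscillates by $O(w^{-2})$. In turn, by incompressibility, the cross products change at a rate $w^2\cdot O(w^{-2})=O(1)$, however large the strain itself is. The estimates close at all scales at once, with a short time playing the role of the small slope in \cite{T}. The factor $w$ is read from the model of \cite{EJe}, which is based on an expansion of the velocity of the type introduced by Kiselev and \v Sver\'ak \cite{KS}.

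Section \ref{sec2} fixes the notation and recalls a bound for Cauchy integrals. Section \ref{sec3} deals with the Beurling transform, the model, and the curves produced by a strain close to that of the model. In Section \ref{sec4} we show that the boundary of the patch is one of these curves, which gives Theorem \ref{teo2}. Theorem \ref{teo1} is deduced in Section \ref{sec5}. Section \ref{sec6} identifies the direction of the new tangent.

\section{Preliminaries}\label{sec2}

\subsection{Basic notation}

We write $a\lesssim b$ or $a=O(b)$ if $|a|\leq Cb$, and $a\approx b$ if $C^{-1}b\leq a\leq Cb$, where $C$ depends only on $\Omega_0$. The argument involves a large parameter $A\geq1$, and \emph{these constants never depend on $A$}. The time $T$ is chosen last, small in terms of $A$ and $\Omega_0$, and always $AT\leq1/4$. By $o(1)$ we mean a quantity which tends to $0$ as $T\to0$ with $A$ fixed, uniformly in the other variables. The variable $t\in[0,T]$ is often omitted.

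\subsection{The initial boundary}

Let $\gamma_0:\T=\R/\ell\Z\to\partial\Omega_0$ be a positively oriented arc length parameterization, and let $E\subset\T$ be the finite set corresponding to the vertices. Dilations map vortex patches to vortex patches, so we may assume that each component of $\T\setminus E$ has length at least $4$. For $\xi\in\T\setminus E$ set
$$d_\xi=\min(1,\dist(\xi,E)),\qquad k_\xi=\log(1/d_\xi).$$
The words ``near a vertex'' will mean that we have fixed a point of $E$ and taken it as the origin of $\T$. If its angle is $\Theta$, then $\gamma_0'(0-)=-e^{i\Theta}\gamma_0'(0+)$. In this situation we write
$$R=R(\xi,\eta)=\max\bigl(|\xi/\eta|,|\eta/\xi|\bigr),\qquad 0<|\xi|,|\eta|\leq1.$$

\subsection{Cauchy integrals}

We need the following form of the Plemelj--Privalov theorem.

\begin{lemma}\label{lempp}
Let $L$ be a rotated Lipschitz graph over $\R$ with slope at most $1$. Let $f:L\to\C$ be supported on a set of diameter $\lesssim r$, with $|f(z)-f(z')|\leq a(|z-z'|/r)^\alpha$, and set $g(z)=\int_L\frac{f(\zeta)}{\zeta-z}\,d\zeta$. Then $|g|\lesssim a$, and
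$$|g(z)-g(z')|\lesssim a\,(|z-z'|/r)^\alpha$$
for $z,z'$ on the same side of $L$. Further, $|g(z)-g(z')|\lesssim a(l/r)^\alpha$ whenever $z,z'$ are joined by a path of length $l$ which avoids $\supp f$.
\end{lemma}

\begin{proof}
Since $\int_L(\zeta-z)^{-2}d\zeta=0$, in the formula for $g'(z)$ we can subtract from $f$ its value at a point of $L$ nearest to $z$. This gives $|g'(z)|\lesssim ar^{-\alpha}\dist(z,L)^{\alpha-1}$, and the H\"older bound follows by integration. As $|f|\lesssim a$, we have $|g|\lesssim a$ at distance at least $r$ from $\supp f$, and hence everywhere. If a path as in the statement meets $L$, we split it at such a point, where $g$ is continuous.
\end{proof}

\section{Auxiliary lemmas}\label{sec3}

\subsection{About the strain of a patch}

Recall that
$$B\chi_\Omega(z)=-\frac1\pi\,{\rm p.v.}\!\int_\Omega\frac{dm(\zeta)}{(z-\zeta)^2}.$$
The field \eqref{eqbs} is bounded and log-Lipschitz, and it satisfies $\partial\ol u=\frac1{2i}B\chi_\Omega$ and $\ol\partial\ol u=\frac1{2i}\chi_\Omega$. In particular, the operator norm of its gradient is
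\begin{equation}\label{eqgrad}
|\nabla u|=|\partial\ol u|+\tfrac12\chi_\Omega.
\end{equation}

\begin{lemma}\label{lemB}
Let $\Omega$ be bounded by a positively oriented Jordan curve with an absolutely continuous parameterization $\gamma:\T\to\C$, $\gamma'\neq0$ a.e. Set $\sigma=\ol{\gamma'}/\gamma'$. For all $z\notin\partial\Omega$ and $\sigma_0\in\C$,
\begin{equation}\label{eqB}
\partial\ol u(z)=\frac1{4\pi}\int_\T\frac{\sigma(\eta)-\sigma_0}{\gamma(\eta)-z}\,\gamma'(\eta)\,d\eta+\frac{i\sigma_0}2\,\chi_\Omega(z).
\end{equation}
On an open interval where $\gamma'$ is continuous and nonzero and $\sigma$ is $\alpha$-H\"older, $\partial\ol u$ has the continuous exterior boundary values
\begin{equation}\label{eqG}
G(\xi)=\frac1{4\pi}\int_\T\frac{\sigma(\eta)-\sigma(\xi)}{\gamma(\eta)-\gamma(\xi)}\,\gamma'(\eta)\,d\eta,
\end{equation}
and $(\ol u\circ\gamma)'=G\gamma'$.
\end{lemma}

\begin{proof}
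Green's formula gives $\partial\ol u(z)=\frac1{4\pi}\int_{\partial\Omega}(\zeta-z)^{-1}d\ol\zeta$; for $z\in\Omega$, a small circle around $z$ contributes nothing. Since $d\ol\zeta=\sigma\,d\zeta$, Cauchy's formula yields \eqref{eqB}. The boundary values exist by Lemma \ref{lempp} and a cutoff. Taking $\sigma_0=\sigma(\xi)$ and letting $z\to\gamma(\xi)$ along the exterior normal, we get \eqref{eqG}. Finally, $\ol u$ is holomorphic outside $\ol\Omega$. We integrate its derivative along a short subarc translated slightly into the exterior, and let the translation tend to $0$.
\end{proof}

The function $\sigma$ is constant along a line, in either orientation. The freedom to subtract $\sigma_0$ in \eqref{eqB} is the form in which we use the cancellation for half planes.

\subsection{About the self-similar model}

The system \eqref{eqmodel} below is the model of \cite{EJe}, written for tangent vectors instead of angles. Its variable $s$ stands for $tk_\xi$. It was proved in \cite{EJo} that acute angles close in this model. We need the exact exponent, and above all the strict inequality $\Lambda>1$.

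\begin{lemma}\label{lemmodel}
Consider a vertex with angle $\Theta$. The limit \eqref{eqLam} exists and $1<\Lambda<1/|\cos\Theta|$. There are $\CC^1$ functions $\Sigma,Y_+,Y_-:[0,\infty)\to\C$ with $\Sigma(0)=0$ and $Y_\pm(0)=\gamma_0'(0\pm)$ such that
\begin{equation}\label{eqmodel}
sY_\pm'=\ol\Sigma\;\ol{Y_\pm},\qquad \Sigma'=\frac1{4\pi}\biggl(\frac{\ol{Y_+}}{Y_+}-\frac{\ol{Y_-}}{Y_-}\biggr).
\end{equation}
They satisfy $|\Sigma(s)|\to\Lambda$ as $s\to\infty$, and
\begin{equation}\label{eqmodel2}
|\Sigma|\leq\min(s,\Lambda),\quad|\Sigma'|\lesssim(1+s)^{-2\Lambda},\quad|Y_\pm'|\leq|Y_\pm|\approx(1+s)^\Lambda.
\end{equation}
Moreover, $-Y_-/Y_+$ has argument $\Theta^*+\delta(s)$, where $|\delta(s)|\leq|\Theta-\Theta^*|$.
\end{lemma}

\begin{proof}
The right side of \eqref{eqQ} is a bounded Lipschitz function of $Q$, so the associated Volterra equation has a unique global solution. Since $Q(0)>0$, the function $sQ'$ is positive and increasing for $s>0$. Hence $Q$ increases to $\infty$.

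Let $\delta_0=\Theta-\Theta^*$. Define $\delta(s)\in(-\pi/2,\pi/2)$, with the sign of $\delta_0$, and $x,y,\vartheta$ by
$$\cos\delta=\tanh Q\Bigl(\frac s\pi\Bigr),\quad x=\frac s{2\pi}\,Q'\Bigl(\frac s\pi\Bigr),\quad y=\frac{s\sin\delta}{2\pi},\quad\vartheta'=-\frac{\sin\delta\cos\delta}{2\pi},$$
with $\vartheta(0)=\arg\gamma_0'(0+)+\delta_0/2$. Then $\delta(0)=\delta_0$, and differentiation gives
\begin{equation}\label{eqxy}
\begin{aligned}
s\delta'&=-2x\sin\delta,&\qquad s\vartheta'&=-y\cos\delta,\\
sx'&=2y^2\cos\delta,& sy'&=y\,(1-2x\cos\delta).
\end{aligned}
\end{equation}
Put
$$\Sigma=(x+iy)e^{-2i\vartheta},\qquad Y_+=|Y_+|e^{i(\vartheta-\delta/2)},\qquad Y_-=-|Y_-|e^{i(\Theta^*+\vartheta+\delta/2)},$$
where $|Y_\pm(0)|=1$ and $s(\log|Y_\pm|)'=x\cos\delta\pm y\sin\delta$. By \eqref{eqxy},
$$\frac{sY_\pm'}{Y_\pm}=(x-iy)e^{\pm i\delta},\qquad\Sigma'=\frac i{2\pi}\,e^{-2i\vartheta}\sin\delta.$$
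Since $\ol{Y_\pm}/Y_\pm=e^{-2i\vartheta\pm i\delta}$, this is \eqref{eqmodel}.

We know that $x$ increases and that $\cos\delta$ increases to $1$. If $x\leq1/2$ for all $s$, then $|y|$ increases, and the equation for $x$ forces $x\to\infty$, which is absurd. So there is $c>0$ such that $2x\cos\delta\geq1+c$ for large $s$. It follows that $|y|\lesssim s^{-c}$, and then that $x=\Lambda+O(s^{-2c})$ for a finite $\Lambda$. Therefore $Q=2\Lambda\log s+O(1)$ for $s\geq1$, that is,
$$|\sin\delta|\approx(1+s)^{-2\Lambda}.$$
This gives the bound for $\Sigma'$. It also shows that $s(\log|Y_\pm|)'-\Lambda$ decays like a power of $s$, whence $|Y_\pm|\approx(1+s)^\Lambda$.

Finally, \eqref{eqxy} implies
\begin{equation}\label{eqmono}
(x^2+y^2)'=\frac{2y^2}s=\frac{x'}{\cos\delta}.
\end{equation}
Thus $|\Sigma|$ increases to $\Lambda$, and $\Lambda^2=\int_0^\infty(x'/\cos\delta)\,ds$ lies strictly between $\Lambda$ and $\Lambda/|\cos\Theta|$. As $|\Sigma'|\leq1$, we also have $|\Sigma|\leq s$ and $|Y_\pm'|\leq|Y_\pm|$.
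\end{proof}

\subsection{About the curves generated by a strain}

For $\xi\in\T\setminus E$ we define the model strain and the model stretching factor by
$$S(t,\xi)=\frac{\Sigma(tk_\xi)}t,\qquad w_\xi=w_\xi(t)=(1+tk_\xi)^\Lambda,$$
where $\Sigma$ and $\Lambda$ belong to the nearest point of $E$. If $d_\xi=1$, then $S=0$ and $w_\xi=1$. Near a vertex,
\begin{equation}\label{eqslow}
w_\eta/w_\xi\leq(1+\log R)^\Lambda\lesssim R^{1/4}.
\end{equation}
Let $p$ be the least of the exponents $\Lambda$ of the vertices, and set
$$h(t)=\frac1{t\,(\log(1/t))^p}.$$
Since $1<p<2\Lambda-1$ for every vertex, $h$ is integrable near $0$, but it is much larger than $t^{-1}(\log(1/t))^{1-2\Lambda}$. Both facts will be used.

Let $\KK$ be the set of measurable functions $F:(0,T)\times(\T\setminus E)\to\C$ such that, for a.e.\ $t$,
\begin{align}
|F(\xi)-S(\xi)|&\leq\min\bigl(Ae^{Atk_\xi},\,h(t)\bigr)&&\text{for all }\xi,\label{K1}\\
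|F(\xi)-F(\eta)|&\leq Aw_\xi^{-2}\bigl(|\xi-\eta|/d_\xi\bigr)^\alpha&&\text{if }|\xi-\eta|\leq d_\xi/2,\label{K2}\\
|F(\xi)-F(-\xi)|&\leq Aw_\xi^{-2}&&\text{near each vertex, }0<\xi\leq1.\label{K3}
\end{align}
By \eqref{eqmodel2}, $S\in\KK$ if $A$ is large. Every $F\in\KK$ satisfies
\begin{equation}\label{eqdom}
|F(t,\xi)|\leq k_\xi+Ad_\xi^{-1/4}.
\end{equation}

Given $F\in\KK$, let $X(t,\xi)$ solve the linear equation
\begin{equation}\label{eqX}
\partial_tX=\ol F\,\ol X,\qquad X(0,\xi)=\gamma_0'(\xi).
\end{equation}
We also write
$$J(t,\xi,\eta)=\imag\bigl(\ol{X(t,\xi)}X(t,\eta)\bigr),\qquad\ve(t,k)=\int_0^t\min\bigl(Ae^{At'k},h(t')\bigr)\,dt'.$$
Notice that $\ve(t,k)=o(1)$ uniformly in $k$. Near a vertex we set
$$D_\xi=|\xi|^\alpha+t+\ve(t,k_\xi).$$

\begin{lemma}\label{lemX}
Let $F\in\KK$, with $T$ small. Then $|X(t,\xi)|\approx w_\xi$, and
\begin{equation}\label{eqJ1}
|J(t,\xi,\eta)-J(0,\xi,\eta)|\lesssim At\bigl(|\xi-\eta|/d_\xi\bigr)^\alpha\qquad\text{if }|\xi-\eta|\leq d_\xi/2.
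\end{equation}
Near a vertex, for $0<|\xi|,|\eta|\leq1$ and $0<\lambda\leq1$,
\begin{align}
|J(t,\xi,\eta)-J(0,\xi,\eta)|&\lesssim At\,R^{1/4},\label{eqJ2}\\
|X(t,\lambda\xi)-Y_\pm(tk_\xi)|&\lesssim\lambda^{-1/2}D_\xi\,w_\xi,\label{eqXY}
\end{align}
where $\pm$ is the sign of $\xi$.
\end{lemma}

\begin{proof}
By \eqref{eqmodel2}, $|\Sigma(s)|/s\leq\Lambda(1+s)^{-1}+C(1+s)^{-2}$. Together with \eqref{K1}, this gives
$$\exp\int_{t'}^t|F(t'',\xi)|\,dt''\lesssim\frac{w_\xi(t)}{w_\xi(t')},\qquad0\leq t'\leq t.$$
Hence $|X|\lesssim w_\xi$. Near a vertex, $Y=Y_\pm(tk_\xi)$ solves $\partial_tY=\ol S\,\ol Y$, so that
$$\partial_t|X-Y|\leq|F|\,|X-Y|+|F-S|\,|Y|.$$
By Gronwall's inequality,
\begin{equation}\label{eqXY0}
|X(t,\xi)-Y_\pm(tk_\xi)|\lesssim\bigl(|\xi|^\alpha+\ve(t,k_\xi)\bigr)w_\xi.
\end{equation}
This implies $|X|\gtrsim w_\xi$ when $d_\xi$ is below a small constant. For the remaining $\xi$ we have $w_\xi\approx1$, and $X=\gamma_0'+o(1)$ by \eqref{eqdom}.

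To get \eqref{eqXY}, let $j=\log(1/\lambda)$ and apply \eqref{eqXY0} at $\lambda\xi$. Then use \eqref{eqslow}, the inequality $\ve(t,k_\xi+j)\leq\lambda^{-1/4}\ve(t,k_\xi)$, and
$$|Y_\pm(tk_\xi+tj)-Y_\pm(tk_\xi)|\lesssim tj(1+j)^\Lambda w_\xi.$$

From \eqref{eqX} we obtain the identity
\begin{equation}\label{eqJ}
\partial_tJ(t,\xi,\eta)=\imag\bigl[(F(\xi)-F(\eta))\,X(\xi)X(\eta)\bigr].
\end{equation}
So \eqref{eqJ1} follows from \eqref{K2}. Near a vertex, we use \eqref{K2} along a chain of $O(1+\log R)$ points, and \eqref{K3} at most once. By \eqref{eqslow}, this gives
$$|F(\xi)-F(\eta)|\,w_\xi w_\eta\lesssim A(1+\log R)^{1+\Lambda}\lesssim AR^{1/4},$$
and \eqref{eqJ2} follows from \eqref{eqJ}.
\end{proof}

The integral $\mu(t)=\int_\T X(t,\xi)\,d\xi$ need not vanish, so we correct $X$ to obtain a closed curve. Fix $\xi_0\in\T$ and a smooth real function $\varphi$ with integral $1$, supported where $\dist(\cdot,E)>3/2$. The \emph{curve generated by $F$} is
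$$\gamma(t,\xi)=\gamma_0(\xi_0)+\int_{\xi_0}^\xi\bigl(X(t,\eta)-\mu(t)\varphi(\eta)\bigr)\,d\eta.$$
We write $\gamma'=\partial_\xi\gamma$ and $\sigma=\ol{\gamma'}/\gamma'$. When working near a vertex, we translate the plane so that $\gamma(t,0)=0$.

\begin{lemma}\label{lemcurve}
Let $F\in\KK$, with $T$ small. Then $\gamma(t,\cdot)$ is a positively oriented Jordan curve, with the following properties.
\begin{itemize}
\item[(i)] For each fixed $\rho>0$, and $T$ small depending also on $\rho$, we have $\gamma'(\xi)=\gamma_0'(\xi)+o(1)$ and $|\gamma(\xi)-\gamma(\eta)|\geq c(\rho)|\xi-\eta|$ whenever $d_\xi\geq\rho$ and $\eta\in\T$.
\item[(ii)] If $|\xi-\eta|\leq d_\xi/2$, then
\begin{equation}\label{eqs1}
|\sigma(\xi)-\sigma(\eta)|\lesssim(d_\xi^\alpha+At)\,w_\xi^{-2}\bigl(|\xi-\eta|/d_\xi\bigr)^\alpha.
\end{equation}
Near a vertex, for $0<|\xi|,|\eta|\leq1$,
\begin{equation}\label{eqs2}
|\sigma(\xi)-\sigma(\eta)|\lesssim R^{1/2}w_\xi^{-2}.
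\end{equation}
\item[(iii)] Near a vertex, $|\gamma(\xi)|\approx|\xi|w_\xi$ for $|\xi|\leq1$, and $|\gamma|\gtrsim1$ on the rest of $\T$. There is $\rho_0>0$, depending only on $\Omega_0$, such that for $0<\pm\xi\leq\rho_0$,
\begin{equation}\label{eqas}
\gamma'(\xi)=Y_\pm(tk_\xi)\bigl(1+O(D_\xi)\bigr),\qquad\gamma(\xi)=\xi\,Y_\pm(tk_\xi)\bigl(1+O(D_\xi)\bigr),
\end{equation}
and both error terms have modulus at most $1/10$.
\item[(iv)] The conclusion of Theorem \ref{teo2} holds for the domain bounded by $\gamma(t,\cdot)$, at each of its vertices.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eqdom}, $X=\gamma_0'+o(1)$ on $\{d_\xi\geq\rho\}$. Since $|X|$ is bounded by a power of $1+k_\xi$, times a constant, we deduce that $\|X-\gamma_0'\|_{L^1(\T)}=o(1)$. Hence $\mu=o(1)$ and $\gamma=\gamma_0+o(1)$. Now (i) follows from the closeness of the derivatives when $|\xi-\eta|$ is small, and from the injectivity of $\gamma_0$ otherwise. The latter also separates the parts of the curve near different vertices.

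If $\varphi(\xi)=\varphi(\eta)=0$, then
$$|\sigma(\xi)-\sigma(\eta)|=\frac{2\,|J(t,\xi,\eta)|}{|X(\xi)|\,|X(\eta)|}.$$
We have $|J(0,\xi,\eta)|\leq1$, and $|J(0,\xi,\eta)|\lesssim|\xi-\eta|^\alpha$ if $|\xi-\eta|\leq d_\xi/2$. So in this case (ii) follows from Lemma \ref{lemX} and \eqref{eqslow}. In the remaining case of \eqref{eqs1} we have $d_\xi=d_\eta=1$. There $|F|\leq A$, and \eqref{K2} and Gronwall's inequality give $|X(\xi)-X(\eta)|\lesssim|\xi-\eta|^\alpha$, which suffices.

The two formulas in \eqref{eqas} follow from \eqref{eqXY}, by taking $\lambda=1$ and by integrating over $0<\lambda<1$. Since $D_\xi\leq\rho_0^\alpha+o(1)$, the errors are as small as we wish. Together with (i), this proves (iii). It also shows that $\xi\gamma'/\gamma$ is close to $1$. Thus $|\gamma|$ is a strictly increasing function of $|\xi|$ on each of the intervals $[0,\rho_0]$ and $[-\rho_0,0]$.

It remains to compare these two branches. Suppose that $0<\xi,\eta\leq\rho_0$ and $|\gamma(\xi)|=|\gamma(-\eta)|=r$. By \eqref{eqas} and \eqref{eqslow}, $r\approx\xi w_\xi$ and $\xi\approx\eta$, with constants independent of $\rho_0$. Since $J(0,0+,0-)=-\sin\Theta$, from \eqref{eqJ2} we get
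\begin{equation}\label{eqcross}
\begin{split}
\imag\bigl(\ol{\gamma(\xi)}\gamma(-\eta)\bigr)&=-\int_0^\xi\!\!\int_0^\eta J(t,\xi',-\eta')\,d\eta'd\xi'\\
&=\xi\eta\,\bigl(\sin\Theta+O(\rho_0^\alpha)+o(1)\bigr).
\end{split}
\end{equation}
For small $\rho_0$ this is nonzero, so the branches do not meet. Hence $\gamma$ is a Jordan curve. It is positively oriented because it is uniformly close to $\gamma_0$.

Since $|k_\xi-k_\eta|\lesssim1$, we have $Y_-(tk_\eta)=Y_-(tk_\xi)(1+O(t))$. By \eqref{eqas} and Lemma \ref{lemmodel},
$$\gamma(-\eta)/\gamma(\xi)=e^{i(\Theta^*+\beta)},\qquad\beta=\delta(tk_\xi)+O(\rho_0^\alpha)+o(1).$$
In particular $|\beta|<\pi/2$, if $\rho_0$ is small. Then \eqref{eqcross} yields
$$\frac{\sin\beta}{\sin(\Theta-\Theta^*)}=\frac{\sin(\Theta^*+\beta)}{\sin\Theta}\approx\frac{\xi\eta}{r^2}\approx w_\xi^{-2}.$$
So $\beta$ has the sign of $\Theta-\Theta^*$, and $0<\Theta^*+\beta<2\pi$. For $r\leq r_0$, with $r_0$ small, the circle $|z|=r$ meets the curve exactly at two such points, transversally. Its intersection with the domain is the counterclockwise arc from $\gamma(\xi)$ to $\gamma(-\eta)$, whose angular measure is $\Theta^*+\beta$. Finally,
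$$\log(1/r)=k_\xi-\Lambda\log(1+tk_\xi)+O(1),$$
and so $1+t\log(1/r)\approx1+tk_\xi$. This proves (iv).
\end{proof}

\section{The main lemma and the proof of Theorem \ref{teo2}}\label{sec4}

We now show that the vortex patch is among the objects just studied.

\begin{lemma}[{\bf Main Lemma}]\label{mainlemma}
If $A$ is large enough and $T$ is small enough, there are $F\in\KK$ and $b:[0,T]\to\C$ such that the curve generated by $F$ satisfies
$$\Phi_t(\gamma_0(\xi))=\gamma(t,\xi)+b(t)\qquad\text{for all }0\leq t\leq T,\ \xi\in\T.$$
\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{teo2}]
By the Main Lemma, $\Omega_t$ is a translate of the domain bounded by $\gamma(t,\cdot)$, and the vertices correspond. So Lemma \ref{lemcurve}(iv) applies.
\end{proof}

We will obtain $F$ as a fixed point. Given $F\in\KK$, let $\gamma$ be the curve generated by $F$, and let $u(t,\cdot)$ be the velocity induced by the domain which it bounds. We denote by $G=\MM F$ the exterior boundary value of $\partial\ol u$, given by \eqref{eqG}. The next lemma turns the flatness estimates \eqref{eqs1} and \eqref{eqs2} into a bound for the oscillation of the Beurling transform.

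\begin{lemma}\label{lemosc}
For $T$ small, $G$ satisfies \eqref{K2} and \eqref{K3} with $A$ replaced by a constant which depends only on $\Omega_0$. Moreover, there is $\rho_1>0$, depending only on $\Omega_0$, such that near a vertex, for $0<\rho\leq\rho_1$,
\begin{equation}\label{eqmainterm}
G(\pm\rho)=\frac1{4\pi}\int_{\rho\leq|\eta|\leq\rho_0}\bigl(\sigma(\eta)-\sigma(\rho)\bigr)\frac{\gamma'(\eta)}{\gamma(\eta)}\,d\eta+O(1),
\end{equation}
and
\begin{equation}\label{eqcircle}
\partial\ol u(z)=G(\rho)+O(1)\qquad\text{if }|z|=\rho w_\rho,\ z\notin\gamma(\T).
\end{equation}
Finally, $|G(\xi)|\lesssim1$ if $d_\xi\geq\rho_1$, and $|\partial\ol u|\lesssim1$ at distance at least $\rho_1$ from the vertices.
\end{lemma}

\begin{proof}
First fix $\rho>0$. By Lemma \ref{lemcurve}(i) and (ii), each point $\gamma(\xi)$ with $d_\xi\geq\rho$ is the center of a disc of radius $c(\rho)$ in which the curve is a Lipschitz graph with slope at most $1$, and in which $\sigma$ has H\"older norm at most $C(\rho)$. The length of the whole curve is $O(1)$. By \eqref{eqB}, Lemma \ref{lempp} and a cutoff, $G$ is bounded and $\alpha$-H\"older on $\{d_\xi\geq\rho\}$, with constants depending only on $\rho$ and $\Omega_0$. Likewise $\partial\ol u$ is bounded at any fixed distance from the vertices. So it only remains to work near a vertex, at scales $\rho\leq\rho_1$, and we are free to choose $\rho_1$.

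Set $r=\rho w_\rho$ and $a=w_\rho^{-2}$. By Lemma \ref{lemcurve}(iii), there is a constant $C_1>1$ such that the annulus
$$U=\{z:\,r/C_1<|z|<C_1r\}$$
contains $\gamma(\xi)$ for $\rho/2\leq|\xi|\leq2\rho$. Using also \eqref{eqslow}, we choose a large constant $M$ and then a small $\rho_1\leq\rho_0/(2M)$ so that
$$|\gamma(\eta)|\leq\frac r{2C_1}\ \text{ if }|\eta|\leq\frac\rho M,\qquad|\gamma(\eta)|\geq2C_1r\ \text{ if }\eta\in\T\setminus(-M\rho,M\rho).$$
Let $I_\pm=\pm[\rho/(2M),2M\rho]$. Take cutoffs $0\leq\psi_\pm\leq1$ supported on $I_\pm$, equal to $1$ on $\pm[\rho/M,M\rho]$, with $|\psi_\pm'|\lesssim1/\rho$. Put $\psi_0=1-\psi_+-\psi_-$ and
$$g_j(z)=\frac1{4\pi}\int_\T\psi_j(\eta)\,\frac{\sigma(\eta)-\sigma(\rho)}{\gamma(\eta)-z}\,\gamma'(\eta)\,d\eta,\qquad j\in\{0,+,-\}.$$
By \eqref{eqB}, $\partial\ol u=g_0+g_++g_-$ outside the curve, while inside the two sides differ by a constant of modulus $1/2$.

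For $z\in U$ and $\eta\in\supp\psi_0$ we have $|\gamma(\eta)-z|\gtrsim|\gamma(\eta)|+r$. Hence, by \eqref{eqs2} and \eqref{eqslow},
\begin{align*}
r\,|g_0'(z)|&\lesssim r+a\int_{-1}^1R(\rho,\eta)^{1/2}\frac{r\,w_\eta}{(|\eta|w_\eta+r)^2}\,d\eta\\
&\lesssim r+a\int_0^\rho\rho^{-1/4}\eta^{-3/4}\,d\eta+a\int_\rho^1\rho^{1/4}\eta^{-5/4}\,d\eta\lesssim a.
\end{align*}
In the last step we used that $r/a=\rho w_\rho^3\lesssim1$. In particular, the oscillation of $g_0$ on $U$ is $O(a)$.

Now we consider $g_\pm$. Apply \eqref{eqXY} with $\xi=\pm2M\rho$ and $\lambda\geq(2M)^{-2}$. If $\rho_1$ and $T$ are small, then on $I_\pm$ the vector $\gamma'$ differs from a constant vector of length $\approx w_\rho$ by a small relative error. So $\gamma(I_\pm)$ is part of a rotated Lipschitz graph with slope at most $1$, and $|\gamma(\eta)-\gamma(\eta')|/r\approx|\eta-\eta'|/\rho$ on $I_\pm$. By \eqref{eqs1} and \eqref{eqs2}, the density $\psi_\pm(\sigma-\sigma(\rho))$, extended by zero, has H\"older seminorm $O(ar^{-\alpha})$ on this graph. Thus $|g_\pm|\lesssim a$ everywhere, by Lemma \ref{lempp}. Together with the bound for $g_0$, this proves \eqref{eqcircle} and
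$$|G(\rho)-G(-\rho)|\lesssim a.$$

Let $\xi,\eta\in[\rho/2,2\rho]$. The exterior boundary values of $g_+$ at $\gamma(\xi)$ and $\gamma(\eta)$ are taken from the same side of its graph. The arc joining these two points does not meet $\gamma(I_-)$, since the curve is simple. So Lemma \ref{lempp} applies to both $g_+$ and $g_-$, no matter how close the two branches are. We get
$$|G(\xi)-G(\eta)|\lesssim a\,(|\xi-\eta|/\rho)^\alpha.$$
The other branch is treated in the same way. This gives the required form of \eqref{K2}.

To prove \eqref{eqmainterm}, notice that $G(\pm\rho)=g_0(z)+O(1)$, where $z=\gamma(\pm\rho)$. The parameters with $|\eta|\leq2M\rho$ contribute $O(1)$ both to $g_0(z)$ and to the integral in \eqref{eqmainterm}. Those outside $[-\rho_0,\rho_0]$ contribute $O(1)$ to $g_0(z)$. On the remaining set $\psi_0=1$, and replacing $\gamma(\eta)-z$ by $\gamma(\eta)$ costs at most a constant times
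$$r\int_\rho^1\frac{d\eta}{\eta^2w_\eta}\lesssim1.\qedhere$$
\end{proof}

\begin{lemma}\label{leminv}
If $A$ is large enough and $T$ is small enough, then $\MM(\KK)\subset\KK$. The inequalities \eqref{K1}--\eqref{K3} for $\MM F$ hold at every $t\in(0,T]$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemosc}, we only have to check \eqref{K1}. Near a vertex, \eqref{eqas} shows that for $0<\pm\eta\leq\rho_0$,
$$\sigma(\eta)=\frac{\ol{Y_\pm}}{Y_\pm}(tk_\eta)+O(D_\eta),\qquad\frac{\gamma'(\eta)}{\gamma(\eta)}=\frac{1+O(D_\eta)}\eta.$$
We insert this in \eqref{eqmainterm}, with $\rho=|\xi|\leq\rho_1$. The term $\sigma(\rho)/\eta$ is odd and integrates to zero. By \eqref{eqmodel} and the change of variables $k=k_\eta$,
$$G(\xi)=\int_0^{k_\xi}\Sigma'(tk)\,dk+O\Bigl(1+tk_\xi+\int_0^{k_\xi}\ve(t,k)\,dk\Bigr).$$
The first integral equals $S(t,\xi)$. For the last one,
$$\int_0^{k_\xi}\ve(t,k)\,dk\leq\int_0^{k_\xi}\frac{e^{Atk}-1}k\,dk\leq\int_0^{k_\xi}At\,e^{Atk}\,dk\leq e^{Atk_\xi}.$$
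Since $G$ and $S$ are $O(1)$ where $d_\xi\geq\rho_1$, we conclude that
\begin{equation}\label{eqfirst}
|G(\xi)-S(\xi)|\leq C_2\,e^{Atk_\xi}\qquad\text{for all }\xi\in\T\setminus E,
\end{equation}
with $C_2$ independent of $A$. Now we fix $A$ larger than $C_2$ and than the constant in Lemma \ref{lemosc}, and so large that $S\in\KK$.

It remains to show that $|G-S|\leq h(t)$. Put $k_*=\log(1/t)/(2At)$. If $k_\xi\leq k_*$, then \eqref{eqfirst} gives $|G-S|\leq C_2t^{-1/2}$. If $k_\xi>k_*$, we compare $\xi$ with the point of the same branch at distance $e^{-k_*}$ from $E$. Both $G$ and $S$ satisfy \eqref{K2}, so their increments between these two points are at most
$$A\sum_{j\geq0}\bigl(1+t(k_*+j\log2)\bigr)^{-2\Lambda}\lesssim\frac At\,(tk_*)^{1-2\Lambda}.$$
In either case,
$$|G(\xi)-S(\xi)|\leq C_2t^{-1/2}+\frac{C(A)}{t\,(\log(1/t))^{2\Lambda-1}}.$$
Since $2\Lambda-1>p$, this is at most $h(t)$ for $T$ small.
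\end{proof}

By \eqref{eqdom}, $\KK$ is a bounded subset of $L^2((0,T)\times\T)$. It is also convex and closed. Hence it is compact and metrizable in the weak topology.

\begin{lemma}\label{lemcont}
The map $\MM:\KK\to\KK$ is continuous in the weak topology.
\end{lemma}

\begin{proof}
Let $F_n\to F$ weakly in $\KK$. By \eqref{eqdom}, \eqref{K2} and Gronwall's inequality, the functions $X_n$ are bounded and equicontinuous on compact subsets of $[0,T]\times(\T\setminus E)$. Passing to the limit in the integral form of \eqref{eqX}, we see that every locally uniform limit of a subsequence equals $X$. So $X_n\to X$ locally uniformly. Since $|X_n|\lesssim w_\xi$, it follows that $\mu_n\to\mu$ and $\gamma_n\to\gamma$ uniformly, and that $\gamma_n'\to\gamma'$ and $\sigma_n\to\sigma$ pointwise off $E$.

Fix $t$ and $\xi\notin E$. For large $n$, the integrands in \eqref{eqG} are bounded by a constant, depending on $\xi$, times $|\eta-\xi|^{\alpha-1}+w_\eta$. This follows from Lemma \ref{lemcurve}(ii) and the local uniform convergence of $\gamma_n'$ when $\eta$ is near $\xi$, and from the injectivity of $\gamma$ otherwise. Thus $\MM F_n\to\MM F$ pointwise, and then in $L^2$ by \eqref{eqdom}.
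\end{proof}

\begin{proof}[\bf Proof of the Main Lemma \ref{mainlemma}]
By Lemmas \ref{leminv} and \ref{lemcont} and the Schauder--Tychonoff theorem, there is $F\in\KK$ with $\MM F=F$. By Lemma \ref{lemB}, $(\ol u\circ\gamma)'=F\gamma'$ off $E$. This derivative is integrable and $u\circ\gamma$ is continuous, so
\begin{equation}\label{equ}
\ol{u(t,\gamma(t,\xi))}-\ol{u(t,\gamma(t,\xi_0))}=\int_{\xi_0}^\xi F\gamma'\,d\eta.
\end{equation}
In particular, $\int_\T F\gamma'\,d\eta=0$. As $X=\gamma'+\mu\varphi$, from \eqref{eqX} we get
$$\ol{\mu'(t)}=\int_\T FX\,d\eta=\mu(t)\int_\T F\varphi\,d\eta.$$
Since $\mu(0)=0$ and $|F|\leq A$ on $\supp\varphi$, we have $\mu\equiv0$. Hence $\gamma'=X$, and \eqref{eqX} and \eqref{equ} give
$$\partial_t\gamma(t,\xi)=u(t,\gamma(t,\xi))-u(t,\gamma(t,\xi_0)).$$

Let $b(t)=\int_0^tu(t',\gamma(t',\xi_0))\,dt'$, and let $\widetilde\Omega_t$ be the domain bounded by $\gamma(t,\cdot)+b(t)$. The velocity induced by $\widetilde\Omega_t$ is $u(t,\cdot-b(t))$, and each curve $t\mapsto\gamma(t,\xi)+b(t)$ is one of its trajectories. This field is bounded and log-Lipschitz, uniformly in $t$, so it has a unique flow of homeomorphisms of $\C$. The flow maps $\partial\Omega_0$ onto $\partial\widetilde\Omega_t$, and therefore $\Omega_0$ onto $\widetilde\Omega_t$. Thus $\widetilde\Omega_t$ is a vortex patch. By the uniqueness in Yudovich's theorem (\cite{Y}; see also \cite[Chapter 8]{MB}), it equals $\Omega_t$, and its flow is $\Phi_t$.
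\end{proof}

\section{The proof of Theorem \ref{teo1}}\label{sec5}

Let $\gamma$ be given by the Main Lemma, and fix $0<t\leq T$. By Lemma \ref{lemcurve}, the curve has a locally H\"older tangent away from the vertices. Near a vertex, we sum \eqref{eqs1} over the dyadic scales below $|\xi|$. Since $A$ is now fixed and
$$\sum_{j\geq0}t\,\bigl(1+t(k_\xi+j\log2)\bigr)^{-2\Lambda}\lesssim(1+tk_\xi)^{1-2\Lambda},$$
the limits $\sigma(0\pm)$ exist, and
\begin{equation}\label{eqtan}
|\sigma(\xi)-\sigma(0\pm)|\lesssim|\xi|^\alpha+(1+tk_\xi)^{1-2\Lambda},\qquad0<\pm\xi\leq1.
\end{equation}
The unit tangent is a continuous square root of $\ol\sigma$ on each branch, so it has one-sided limits too.

To estimate its modulus of continuity, consider two points $\gamma(\xi),\gamma(\eta)$ of the same branch, joined by an arc of small length $l$. Since $|\gamma'|\gtrsim1$, we have $|\xi-\eta|\lesssim l$. We use \eqref{eqs1} if $|\xi|\geq l^{1/2}$, and \eqref{eqtan} otherwise. This gives
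$$|\sigma(\xi)-\sigma(\eta)|\lesssim l^{\alpha/2}+\bigl(t\log(1/l)\bigr)^{1-2\Lambda}.$$
This is a Dini modulus because $2\Lambda-1>1$, and (a) is proved.

The interior angle at the vertex equals $\lim_{r\to0}\Theta(t,r)$. By Theorem \ref{teo2}, this limit is $\Theta^*$, which proves (b).

For (c), observe that the circles $|z|=\rho w_\rho$, $0<\rho\leq\rho_1$, cover the punctured disc of radius $\rho_1$ around the vertex. On each of them, by \eqref{eqcircle} and Lemma \ref{leminv},
$$\partial\ol u(z)=\frac{\Sigma(tk_\rho)}t+O(h(t)).$$
Outside these discs $|\partial\ol u|\lesssim1$, by Lemma \ref{lemosc}. Recall that $|\Sigma|\leq\Lambda$ and that $|\Sigma(s)|\to\Lambda$ as $s\to\infty$. So, by \eqref{eqgrad},
$$t\,\|\nabla u(t,\cdot)\|_\infty=\max\Lambda+O\bigl((\log(1/t))^{-p}\bigr),$$
where the maximum is over the vertices. This implies (c) for small $T$. \qed

\section{The direction of the new tangent}\label{sec6}

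For $t>0$, the two sides which meet at a vertex have a common tangent line $L_t$. Let $L_0$ be the line which bisects the acute angle between the two initial tangent lines. It turns out that $L_t$ does not tend to $L_0$ as $t\to0$.

\begin{theorem}
Under the assumptions of Theorem \ref{teo1}, as $t\to0+$ the line $L_t$ converges to the line obtained by rotating $L_0$ about the vertex through the angle
$$\Psi=\frac12\int_0^\infty\frac{\sinh Q}{\cosh^2Q}\,ds\in\Bigl(0,\frac\pi2\Bigr).$$
The rotation is clockwise if $\Theta>\Theta^*$, and counterclockwise if $\Theta<\Theta^*$.
\end{theorem}

\begin{proof}
We use the notation from the proof of Lemma \ref{lemmodel}. The line $L_0$ has direction $e^{i\vartheta(0)}$, and the definition of $\vartheta$ gives
$$\vartheta(\infty)-\vartheta(0)=-\operatorname{sgn}(\Theta-\Theta^*)\,\Psi.$$
Letting $\xi\to0$ in \eqref{eqas}, we obtain
$$\bigl|\sigma(t,0\pm)-e^{-2i\vartheta(\infty)}\bigr|\lesssim t+\int_0^th(t')\,dt',$$
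which tends to $0$ with $t$.

To bound $\Psi$, regard $x^2+y^2$ as a function of $x\in(0,\Lambda)$. By \eqref{eqmono} it is strictly concave, and its limits at the end points are $0$ and $\Lambda^2$. Hence $y^2>x(\Lambda-x)$. Since $|\vartheta'|=x'/(2|y|)$ by \eqref{eqxy},
$$\Psi<\int_0^\Lambda\frac{dx}{2\sqrt{x(\Lambda-x)}}=\frac\pi2.\qedhere$$
\end{proof}

\end{document}
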